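\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{hyp}[equation]{Hypotheses}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\A{\mathbb A}
\def\Q{\mathbb Q}\def\C{\mathbb C}\def\K{\mathcal K}
\def\E{\mathcal E}\def\O{\mathcal O}
\def\<{\langle}\def\>{\rangle}
\def\s{{}^\sigma}\def\nrm{\|\cdot\|}\def\mot{\mathrm m}

\title[Deligne's conjecture over the field of coefficients]
{Deligne's conjecture for tensor products of unitary motives, over the field of coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider conjugate self-dual cohomological cuspidal representations of $GL(n)$ and $GL(n')$ over an imaginary quadratic field, which descend to suitable unitary groups. They define motives $M$ and $M'$ in the cohomology of ball quotients, with coefficients in a number field $E$. Assume that neither highest weight has three equal entries. We prove that the quotient of any critical value of the $L$-function of $M\otimes M'$ by Deligne's period has its square in $E$. The quotient itself lies in $E$, as Deligne conjectured, if $n$ and $n'$ are even. The same holds if both are odd, once the determinants of the motives are normalized. In the remaining case the only obstruction is the period of a rank one motive with trivial Galois representations.
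\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Deligne's conjecture \cite{De} says that a critical value of a motivic $L$-function is a multiple of a determinant of periods, and that the multiplier belongs to the field of coefficients of the motive. Automorphic methods tend to deliver something else: a formula in terms of automorphic invariants, whose relation to Deligne's determinant remains to be established.

The main theorem of Grobner and Harris \cite[Thm.~1.3]{GH} is of this kind. Let $\Pi$ and $\Pi'$ be conjugate self-dual cohomological cuspidal representations of $GL_n$ and $GL_{n-1}$ over an imaginary quadratic field $\K$. Suppose that their highest weights interlace and that consecutive entries differ by at least $2$. The theorem expresses the critical values of $L(s,\Pi\times\Pi')$ through Petersson norms $P^{(j)}(\Pi)$, $P^{(k)}(\Pi')$ of holomorphic forms on unitary groups. The agreement with Deligne's period is left as an ``Optimistic Comparison''.

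Lin determined the archimedean constant \cite{Lin1} and treated other ranks and CM fields \cite{Lin2}; see also \cite{GL}. Grobner, Harris and Lin \cite{GHL1,GHL2} found how to reach Deligne's period, by applying the Ichino--Ikeda formula to coherent cohomology of ball quotients. Their comparison requires the weights to be roughly $(n+4)$-regular and depends on a conjecture on archimedean integrals. Januszewski \cite{Ja} has recently evaluated these integrals. Over $\K$ he deduces the period relation at one embedding and over a larger field, assuming a conjecture on the non-vanishing of central values and a condition on de Rham structures.

The purpose of the present paper is to carry out the comparison over the field of coefficients itself, at all its embeddings and without a non-vanishing hypothesis. We allow all ranks, all relative positions and all critical points, and we assume less regularity than \cite{GH}.

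The first step is purely automorphic. Put $\Pi^\mot=\Pi\nrm^{(1-n)/2}$, and call the twists of such representations by algebraic Hecke characters \emph{motivic}. A motivic representation $\Xi$ has Hodge numbers $p_1>\dots>p_n$.

\begin{thm}\label{thmA}
Fix $\sigma\in{\rm Aut}(\C/\K)$. To every motivic $\Xi$ of rank $n$ one can attach $\rho_0(\Xi),\dots,\rho_n(\Xi)\in\C^\times$ such that, whenever $0$ is critical for $L(s,\Xi\times\Xi')$,
\begin{equation}\label{fact}
\sigma\big(L(0,\Xi_f\times\Xi'_f)\big)=\prod_{k=1}^{n'}\rho_{j(k)}(\Xi)\prod_{i=1}^{n}\rho_{j'(i)}(\Xi')\cdot L(0,\s\Xi_f\times\s\Xi'_f).
\end{equation}
Here $j(k)=\#\{i:p_i+p'_k\geq0\}$ and $j'(i)=\#\{k:p_i+p'_k\geq0\}$.
\end{thm}

For sufficiently regular weights, formulas of this shape are due to Lin \cite{Lin2} and to Grobner--Harris--Lin--Raghuram (see \cite{GHL2}). We need arbitrary weights and central values, and so we give a proof. It uses cross ratios of $L$-values, an idea of Chen \cite{Ch}.

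The second step identifies the $\rho_j$, under the following assumptions.

\begin{hyp}\label{hyp}
$\Pi$ is a conjugate self-dual cohomological cuspidal representation of $GL_n(\A_\K)$, and
\begin{enumerate}
\item $\Pi$ is a base change from a definite unitary group and from one of signature $(n-1,1)$;
\item the highest weight $(\mu_1,\dots,\mu_n)$ of $\Pi$ does not have three equal entries.
\end{enumerate}
\end{hyp}

Both conditions follow from those of \cite{GH}. By (1), there is a motive $M$ over $\K$ attached to $\Pi^\mot$ in the cohomology of a ball quotient, with coefficients in a number field $E\supset\K$. It has periods $Q_1(M),\dots,Q_n(M)$ and a period determinant $\delta^+(M)$, all in $(E\otimes_\Q\R)^\times$; see Section \ref{sec:mot}. Let $M(\omega)$ be the CM motive of the central character $\omega$ of $\Pi^\mot$. For a period $x$, with component $x^\sigma$ at $\sigma|_E$, write $[x]=\sigma(x^{\rm id})/x^\sigma$.

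\begin{thm}\label{thmB}
Under Hypotheses \ref{hyp}, for all $\sigma\in{\rm Aut}(\C/\K)$ and $0\le j\le n$,
$$\rho_j(\Pi^\mot)=\big[\delta^+(M(\omega))\,Q_1(M)\cdots Q_j(M)\big].$$
\end{thm}

Put $\epsilon(M)=\delta^+(M)/\delta^+(M(\omega))$. This is the period of the rank one motive $N(M)=\det M\otimes M(\omega)^\vee$, whose Galois representations are trivial. Let $R$ denote restriction of scalars from $\K$ to $\Q$. Here is our main theorem.

\begin{thm}\label{main}
Let $\Pi$ and $\Pi'$, of arbitrary ranks $n$ and $n'$, satisfy Hypotheses \ref{hyp}, and let $M$, $M'$ be their motives, with coefficients in $E$. Then $\epsilon(M)^2,\epsilon(M')^2\in E^\times$, and for every critical integer $m$,
$$\frac{L(m,R(M\otimes M'))}{c^+(R(M\otimes M')(m))}\ \in\ \epsilon(M)^{n'}\epsilon(M')^{n}\cdot E\ \subset\ E\otimes_\Q\C.$$
In particular, the square of this quotient always lies in $E$. Moreover:
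\begin{enumerate}
\item If $n$ and $n'$ are even, Deligne's conjecture holds for $R(M\otimes M')(m)$.
\item If $n$ and $n'$ are odd, it holds after $M$ and $M'$ are replaced by $M\otimes N(M)$ and $M'\otimes N(M')$, which have the same $L$-functions.
\item If $n$ is even, $n'$ is odd and the critical value is not zero, it is equivalent to $\epsilon(M)\in E$.
\end{enumerate}
\end{thm}

The condition in (3) would follow from Deligne's conjecture that every motive of rank one is of CM type \cite[Conj.~8.1]{De}. We do not prove it. Thus, for ranks of opposite parity and after a quadratic extension of $E$, what is missing is a sign at each embedding.

The proof of Theorem \ref{thmB} follows the induction of \cite{GHL1}. We choose the auxiliary representations so that the induction loses no regularity and so that the archimedean integral becomes a telescoping sum. The rationality of that integral is thereby obtained independently of \cite{Ja}. These representations have very singular weights, which is why Theorem \ref{thmA} is needed in full. As in \cite{GHL2}, we take the endoscopic classification for unitary groups \cite{Mok,KMSW} as established.

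\section{Unitary groups and base change}

\subsection{Standing notation}
We fix $\K\subset\C$ and write $c$ for complex conjugation. The letter $\sigma$ always denotes an element of ${\rm Aut}(\C/\K)$. If $x\in\C^\times$ is attached to some data and $x^\sigma\in\C^\times$ to their $\sigma$-conjugates, we put $[x]=\sigma(x)/x^\sigma$. We write $\kappa=[2\pi i]=\sigma(2\pi i)/2\pi i$. For an algebraic group $G$, the symbol $[G]$ denotes its adelic quotient.

\subsection{Motivic representations and critical points}
Let $\Xi$ be motivic. Then $\Xi_\infty$ is induced from characters $z^{-p_i}\bar z^{-q_i}$, with integers $p_1>\dots>p_n$ and $p_i+q_i=w$. We call $(p_i,q_i)$ the \emph{types} and $w$ the \emph{weight}. All local components are essentially tempered, and $\Xi$ has $\ell$-adic Galois representations whose Frobenius eigenvalues are the Satake parameters and whose Hodge--Tate weights are the $p_i$ and $q_i$; see \cite{Ca}. There is a motivic $\s\Xi$ with the same types and with $\sigma$-conjugate Satake parameters \cite[Thm.~3.13]{Cl}.

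A \emph{sum} is a finite isobaric sum of motivic representations, possibly of different weights. For two sums put $\Lambda(\Sigma,\Sigma')=L(0,\Sigma_f\times\Sigma'_f)$. To each type of $\Sigma$ we attach the \emph{left point} $(p,-q)$, and to each type of $\Sigma'$ the \emph{right point} $(-p'-\frac12,q'+\frac12)$. We write $(x,y)>(x',y')$ if $x>x'$ and $y>y'$, and we call $x-y$ the \emph{level} of $(x,y)$.

A left point lies above a right point if $p+p'\ge0>q+q'$, and below it if $q+q'\geq 0>p+p'$. So $0$ is critical exactly when every left point is comparable with every right point. We then say that the pair is critical. It \emph{interlaces} if its points form an alternating chain $P_1>P_1'>P_2>\dots>P'_{N-1}>P_N$, with the $P_i$ on the left.

\begin{lem}\label{noncentral}
For a critical pair of motivic representations, $\Lambda(\Xi,\Xi')$ is finite. It is non-zero if the left and right points have different levels.
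\end{lem}
\begin{proof}
We never have $p+p'=q+q'$, so $\Xi'$ is not a twist of $\Xi^\vee$ by a power of the norm, and there is no pole. If the levels differ, the point lies outside the open critical strip. Apply the non-vanishing theorem of Jacquet--Shalika and Shahidi, together with the functional equation.
\end{proof}

\subsection{Descent}\label{descent}
If $\Pi$ is conjugate self-dual, cohomological and cuspidal, then $\Pi_\infty$ is induced from characters $(\bar z/z)^{a_i}$ with $a_1>\dots>a_n$ in $\frac{n-1}2+\Z$. The Hodge numbers of $\Pi^\mot$ are $p_i=a_i+\frac{n-1}{2}$. Hypothesis \ref{hyp}(2) says that no $r$ satisfies $a_{r-1}-a_r=a_r-a_{r+1}=1$.

Let $V$ be a Hermitian space of dimension $n$ over $\K$. We use the following facts from \cite{Mok,KMSW}; compare \cite[\S1]{GHL2}. Every discrete automorphic representation of $U(V)$ has a base change, compatible with infinitesimal characters and with local components at split primes. Those with base change $\Pi$ as above are exactly the restricted tensor products of members of the local $L$-packets. They are cuspidal and tempered, and have multiplicity one. The packet at infinity consists of the discrete series whose contragredient has infinitesimal character $(a_i)$. The packet at a prime where $U(V)$ is quasi-split is not empty.

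\begin{lem}\label{hyperplane}
If $V$ has signature $(n-1,1)$, $n\geq2$, there is a hyperplane $V'$ of signature $(n-2,1)$ such that every cohomological cuspidal base change from $U(V')$ is also a base change from a definite unitary group.
\end{lem}
\begin{proof}
Fix an inert prime $\ell$. Let $V'$ be the orthogonal complement of a positive vector. If $n-1$ is even, choose this vector by weak approximation so that $U(V')$ is not quasi-split at $\ell$. For either parity, a parameter with non-empty packet on $U(V'_\ell)$ then has non-empty packets for both Hermitian spaces of dimension $n-1$ over $\K_\ell$. There is a definite space that agrees with $V'$ at all primes other than $\ell$, and the facts above apply to it.
\end{proof}

\section{Whittaker periods for two Eisenstein representations}

This section proves a version of \cite[Thm.~1.1]{GH} in which neither representation has to be cuspidal.

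\begin{thm}\label{whit}
Fix $\sigma$. There are $\C^\times$-valued functions $a$ and $b$ on sums such that, for every interlacing pair,
$$\sigma\Lambda(\Sigma,\Sigma')=a(\Sigma)\,b(\Sigma')\,\Lambda(\s\Sigma,\s\Sigma').$$
\end{thm}

The relevant integral diverges in general. It was regularized in \cite{IY}, and the last section of \cite{GH} raises the question of a cohomological interpretation. We avoid regularization by an argument in the manner of Manin and Drinfeld.

\subsection{Eisenstein classes}
Let $G=GL_N$ and $H=GL_{N-1}$ over $\K$, with $H$ in the upper left corner. Order the summands of $\Sigma$ by increasing weight, induce unitarily and twist by $\nrm^{(N-1)/2}$; call the result $I$. Define $I'$ from $\Sigma'$ in the same way, with the twist $\nrm^{-N/2}$. Then $\Lambda(\Sigma,\Sigma')=L(\frac12,I_f\times I'_f)$.

Since the points form chains, $I_\infty$ and $I'_\infty$ are irreducible, generic and cohomological, with coefficients $\E$ and $\E'$, say. Their cohomology begins in degrees $b_N=\binom N2$ and $b_{N-1}$, where it is one-dimensional \cite[III.3.3]{BW}. Interlacing is the branching condition for the existence of an $H$-invariant form $T:\E\otimes\E'\to\C$. We normalize $T$, and generators of the two cohomology spaces of the Whittaker models, as in \cite[\S1]{JLS}. Then $T$ is defined over $\K$, and each generator depends only on its own representation.

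Let $S_N=G(\K)\backslash G(\A_\K)/U(N)\R_+$. The subscript $\Sigma$ will denote the generalized eigenspace, for the Hecke operators at almost all places, with the eigenvalues of $I$.

\begin{lem}\label{eis}
Eisenstein series realize $I$ in the space of automorphic forms, and the Whittaker coefficient is injective on it. The resulting map $\Theta:W(I_f)\to H^{b_N}(S_N,\E)_\Sigma$ from the Whittaker model is an isomorphism.
\end{lem}
\begin{proof}
No two summands differ by a power of the norm, because their points would not form a chain. Hence the Eisenstein series are holomorphic in the closed positive chamber, and no Levi subgroup has a residual representation with this cuspidal support \cite{MW89}. The Whittaker coefficient is a product of Jacquet integrals, divided by Rankin--Selberg values in the region ${\rm Re}\,s\geq1$. These values are finite and non-zero. The Whittaker map is injective on standard modules \cite{JS83}.

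By \cite[Thms.~14, 18]{Fr}, \cite{FS} and \cite[Thm.~4.4]{JS81}, $H^*(S_N,\E)_\Sigma$ is the relative Lie algebra cohomology of the automorphic forms with this cuspidal support. Franke's filtration of that space has a single step. So the space is induced from the cuspidal datum tensored with a symmetric algebra $S(\mathfrak a)$, and $I$ corresponds to the constants. In the formula of \cite[III.3.3]{BW}, the inclusion of $I$ induces the projection $\wedge^*\mathfrak a^*\to\wedge^0\mathfrak a^*$. It is therefore an isomorphism in the lowest degree.
\end{proof}

The same holds for $I'$, with the inverse additive character. Let $t\in\widehat\Z^\times$ be the cyclotomic character of $\sigma$, and put $t_\sigma={\rm diag}(t^{1-N},\dots,t^{-1},1)\in H(\A_{\K,f})$. For Whittaker functions on either group put $\s W(g)=\sigma(W(t_\sigma g))$. This gives $\sigma$-linear equivariant isomorphisms onto the Whittaker models for $\s\Sigma$ and $\s\Sigma'$. By uniqueness of Whittaker functionals, these models have only scalar endomorphisms. Lemma \ref{eis} therefore gives non-zero constants with
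\begin{equation}\label{a0}
\sigma\Theta(W)=a_0(\Sigma)\,\Theta(\s W),\qquad \sigma\Theta(W')=b_0(\Sigma')\,\Theta(\s W').
\end{equation}

\subsection{A Hecke operator}
\begin{lem}\label{place}
There are infinitely many places $v$, of norm $q$, at which the Satake parameters of $\Sigma\times\Sigma'$ all differ from $1$ and from $q^{-1}$.
\end{lem}
\begin{proof}
Consider the Galois representations of $\Xi\times\Xi'$ and $\Xi\times\Xi'\nrm^{-1}$, for all summands $\Xi$, $\Xi'$. By temperedness, only those of weight zero can have a Frobenius eigenvalue $1$. Let $r$ be their sum. By criticality, no Hodge--Tate weight of $r$ is zero. By Sen's theorem \cite{Sen}, the determinant does not vanish identically on the Lie algebra of the image of $r$. So the image contains an element without the eigenvalue $1$. This is an open condition, and we conclude by Chebotarev's theorem.
\end{proof}

Fix such a $v$, at which all data are unramified. Write $G_v=G(\K_v)$, and so on. Let $\alpha_i$ be the Satake parameters of $I_v$. Let $z$ be the element of the spherical Hecke algebra of $H_v$ whose Satake transform is
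$$\prod_{i,j}(1-x_j\alpha_i^{-1}q^{1/2})(1-x_j\alpha_i^{-1}q^{-1/2}).$$
Its conjugate $\s z$ is the corresponding element for $\s\Sigma$. By Lemma \ref{place}, $z$ has a non-zero eigenvalue on the spherical vector of $I_v'^\vee$.

Let $\mathcal F$ be the set of proper parabolic subgroups of $G$ that contain the diagonal torus and the standard Borel subgroup of $H$. They are the stabilizers of flags made of subspaces $\<e_1,\dots,e_k\>$ and $\<e_1,\dots,e_k,e_N\>$. For $P\in\mathcal F$, with Levi factor $L$, and a representation $X$ of $L_v$, let $J_P(X)$ be the $H_v$-module of restrictions to $P_vH_v$ of the functions in ${\rm Ind}_{P_v}^{G_v}X$.

\begin{lem}\label{nilp}
Suppose that $X$ is admissible and that all its irreducible subquotients have the supercuspidal support of $I_v$. Then $z$ is locally nilpotent on $J_P(X)^{H(\O_v)}$.
\end{lem}
\begin{proof}
$J_P(X)$ is unitarily induced from the representation $X\otimes\delta_P^{1/2}\delta_{P\cap H}^{-1/2}$ of the parabolic subgroup $P\cap H$ of $H$. Some block $GL_k$ of $L$ lies in $H$, and on it the twist is $|\det|^{\pm1/2}$. The element $z$ acts through its image in the Hecke algebra of $L\cap H$. This image is a multiple of the product of the factors of $z$ that involve the $k$ variables of the block. On the twisted $X$, the generalized eigenvalues of these variables are among the $\alpha_iq^{\pm1/2}$.
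\end{proof}

\subsection{Relative cohomology}
Fix a neat level $U^v$ away from $v$. For a level $U_v$ at $v$, let $\bar S$ be the Borel--Serre compactification of $S_N/U^vU_v$. For $P\in\mathcal F$, let $Z_P$ be the part of the closed face of $P$ on which $g_v\in P_vH_vU_v$. Let $Z$ be the union of the $Z_P$; it is a union of closed boundary hypersurfaces. All cohomology groups below are taken in the limit over $U_v$. They carry commuting actions of $H_v$ and of the Hecke algebra of $G$ away from $v$.

\begin{lem}\label{bdry}
The operator $z$ is locally nilpotent on the $H(\O_v)$-invariants of $H^*(Z,\E)_\Sigma$.
\end{lem}
\begin{proof}
The sets $P_v\backslash P_vH_v$ are the closed $H_v$-orbits in the flag varieties: each member of the flag either contains $e_N$ or lies in $\<e_1,\dots,e_{N-1}\>$. So in the limit an intersection of sets $Z_P$ is empty or is again such a set. By Mayer--Vietoris it suffices to treat one $Z_P$.

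The cohomology of the whole face of $P$ is induced from the cohomology of the locally symmetric space of $L$ with coefficients in $H^*(\mathfrak n_P,\E)$. Hence $H^*(Z_P,\E)_\Sigma=J_P(X)$ with $X$ admissible. By \cite[Thm.~18]{Fr}, the irreducible subquotients of $X$ are local components of automorphic representations of $L$ with the Hecke eigenvalues of $I$. By \cite[Thm.~4.4]{JS81}, these have the cuspidal support of $I$. Now apply Lemma \ref{nilp}.
\end{proof}

Let $Y=H(\K)\backslash H(\A_\K)/U(N-1)$, of dimension $b_N+b_{N-1}$. Integrals over $Y$ are computed at a finite level and multiplied by the (rational) volume of that level. Let $\mathcal C$ be the space of closed $\E$-valued automorphic $b_N$-forms of level $U^v$ whose constant term along each $P\in\mathcal F$ vanishes for $g_v\in P_vH_v$.

\begin{lem}\label{rel}
There are an equivariant map $\mathcal C\to H^{b_N}(\bar S,Z;\E)$, $\eta\mapsto\eta^{\rm rel}$, which lifts the cohomology class, and an $H_v$-invariant pairing
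$$\<\ ,\ \>:H^{b_N}(\bar S,Z;\E)\times H^{b_{N-1}}(S_{N-1},\E')\to\C,$$
which commutes with $\sigma$. Every $\eta\in\mathcal C$ is rapidly decreasing on $Y$, and $\<\eta^{\rm rel},\eta'\>=\int_YT(\eta\wedge\eta')$ for every closed automorphic form $\eta'$.
\end{lem}
\begin{proof}
Work at a level that fixes $\eta$. Let $u$ be the product of defining functions of all boundary hypersurfaces, and $u_Z$ the product for those in $Z$. Consider the sheaf $\mathcal A^\bullet$ on $\bar S$ of smooth forms on the interior such that, in charts and flat frames, each derivative is $O(u^{-B}u_Z^A)$ for some $B$ and all $A$.

This sheaf is fine. Near a point of $Z$ it is acyclic, by integration in a normal direction starting from $Z$. Near any other point it resolves $\E$, by contraction to an interior point. So it computes $H^*(\bar S,Z;\E)$, as does the subcomplex of forms that are smooth on $\bar S$ and vanish near $Z$. By the estimate for an automorphic form minus a constant term \cite[I.2.10]{MW95}, $\eta$ is a section of $\mathcal A^\bullet$. This defines $\eta^{\rm rel}$.

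Let $h$ lie in a Siegel set of $H(\A_\K)$, with split component $(y_1,\dots,y_{N-1})$ and arbitrary determinant. Insert $y_N=1$ into this sequence according to size. This places $h$ in a Siegel set of $G$ for a Borel subgroup in $\mathcal F$. As $1$ is one of the entries, some simple root is $\gg\|h\|^\delta$, for a fixed $\delta>0$. The corresponding hypersurface belongs to $Z$. Thus $u_Z(h)\ll\|h\|^{-\delta}$, while $u(h)^{-1}$ grows at most polynomially.

It follows that $Y\to\bar S\setminus Z$ is proper. The pairing is then defined topologically, by pull-back, cup product, $T$ and the fundamental class. It also follows that sections of $\mathcal A^\bullet$ are rapidly decreasing on $Y$. Write $\eta=\eta_0+d\xi$, where $\eta_0$ vanishes near $Z$ and $\xi$ is a section of $\mathcal A^\bullet$. Stokes' theorem on the complete manifold $Y$ gives $\int_YT(d\xi\wedge\eta')=0$, which proves the formula.
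\end{proof}

\subsection{Proof of Theorem \ref{whit}}
Let $Z^\circ(W,W')$ be the value at $\frac12$ of the product of the finite Rankin--Selberg integrals, each divided by its $L$-factor. We use rational measures. A local integral is a Laurent series in $q^{1/2-s}$ whose coefficients are finite sums, and the $L$-factor is the normalized generator of the ideal that these series span \cite[\S9]{JPSS}. So every local factor of $Z^\circ$ is a non-zero form, and
$$\sigma Z^\circ(W,W')=Z^\circ(\s W,\s W').$$

Take $W'_v$ spherical and $W_v=z^kW_v^0$ with $W_v^0$ spherical. Since $z$ has a non-zero eigenvalue on $I_v'^\vee$, we can choose the other components so that $Z^\circ(W,W')\neq0$. Apply Lemma \ref{nilp} to the Jacquet modules of $I_v$. For $k$ large, it shows that the form $\eta_W$ representing $\Theta(W)$ belongs to $\mathcal C$. The same holds for $\eta_{\s W}$.

The mirabolic subgroup of $G_v$ is contained in $P_vH_v$ for every standard $P$. So the coefficients of $\eta_W$ are cuspidal on the mirabolic subgroup and have the usual Fourier--Whittaker expansion there. Their global Rankin--Selberg integrals are entire by Lemma \ref{rel}, and they unfold as usual for ${\rm Re}\,s\gg0$. Therefore
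\begin{equation}\label{unfold}
\<\eta_W^{\rm rel},\Theta(W')\>=C\cdot Z^\circ(W,W')\,\Lambda(\Sigma,\Sigma'),
\end{equation}
where $C$ depends only on the types.

By the archimedean period relation and non-vanishing theorem of Jin, Liu and Sun \cite[Thm.~1.6]{JLS}, $C$ is the product of $L(\frac12,I_\infty\times I'_\infty)$, a non-zero constant depending on $N$, a power of $i$ depending on $\E$, and a power of $i$ depending on $\E'$. The $L$-factor lies in $\Q^\times\pi^e$, with $e=\sum\min(p+p',q+q')$. Interlacing prescribes which term attains each minimum. Hence $C\in\Q^\times C_1(\Sigma)C_2(\Sigma')$ for non-zero constants $C_1(\Sigma)$ and $C_2(\Sigma')$.

Finally, put $x=\sigma(\eta_W^{\rm rel})-a_0(\Sigma)\eta_{\s W}^{\rm rel}$. This class is $H(\O_v)$-invariant and has the Hecke eigenvalues of $\s\Sigma$. By \eqref{a0} it maps to zero in $H^{b_N}(S_N,\E)$. So it comes from an $H(\O_v)$-invariant class in $H^{b_N-1}(Z,\E)_{\s\Sigma}$, and Lemma \ref{bdry} shows that a power of $\s z$ kills it. On the other hand, $\s z$ multiplies the linear form $\<\,\cdot\,,\Theta(\s W')\>$ by a non-zero scalar. Hence $\<x,\Theta(\s W')\>=0$. Applying $\sigma$ to \eqref{unfold} now gives the theorem, with $a=a_0C_1/\sigma(C_1)$ and $b=b_0C_2/\sigma(C_2)$. \qed

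\section{Motives}\label{sec:mot}

\subsection{Deligne's period of a tensor product}
Let $M$ be a pure motive over $\K$ with coefficients in $E$, where $\K\subset E\subset\C$. Only its Betti and de Rham realizations will be used. The $L$-values and the period $c^+$ of $R(M)$ lie in $E\otimes_\Q\R=E\otimes_\K\C$. An invertible element $x$ of this algebra lies in $E$ if and only if $[x]=1$ for all $\sigma\in{\rm Aut}(\C/\K)$. So nothing is lost by considering only these $\sigma$. We describe all periods at the given embedding of $E$.

Write $M_{dR}=M^+\oplus M^-$, where the two actions of $\K$ agree on $M^+$ and are conjugate on $M^-$. Put $M_\C=M_B\otimes_E\C$. The comparison isomorphisms for the two embeddings of $\K$, together with the infinite Frobenius, give
$$M^+\otimes_E\C\ \cong\ M_\C\ \cong\ M^-\otimes_E\C .$$
The two Hodge filtrations become the filtrations of $M_\C$ by $p$ and by $q$.

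Suppose that $M_\C$ is a sum of lines of types $(p_i,q_i)$, with $p_1>\dots>p_n$. Let $e_i^\pm$ be a generator of the $i$-th line that is $E$-rational in ${\rm gr}\,M^\pm$, and let $e$ be a basis of $\det M_B$. Define
$$e_i^+=Q_i(M)\,e_i^-,\qquad e=\delta^\pm(M)\,e_1^\pm\wedge\dots\wedge e_n^\pm .$$
These are variants of the invariants of \cite[\S1]{H97}. Up to $E^\times$ we have
$$\delta^-(M)=\delta^+(M)\prod_iQ_i(M)=\delta^+(M^c),\qquad \delta^\pm(\Q(1))=2\pi i.$$

\begin{lem}\label{cplus}
If $m$ is critical then, up to $E^\times$,
$$c^+(R(M\otimes M')(m))=(2\pi i)^{mnn'}\delta^+(M)^{n'}\delta^+(M')^n\prod_{p_i+p'_k\geq m}Q_i(M)Q_k(M').$$
\end{lem}
\begin{proof}
Put $X=M\otimes M'(m)$. The $+$ part of the Betti realization of $R(X)$ is isomorphic to $X_B$. So $c^+$ is the determinant of $X_\C\to(X^+/F^0\oplus X^-/F^0)\otimes_E\C$. A rational basis of the determinant of the target is the wedge of the $e_i^+\otimes e_k'^+$ with $p_i+p'_k<m$ and of the remaining $e_i^-\otimes e_k'^-$.
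\end{proof}

An algebraic Hecke character $\chi$ has a CM motive $M(\chi)$, multiplicative in $\chi$. Deligne's conjecture is known for these motives \cite{Bl,Sch}: if $0$ is critical, $L(0,\chi_f)$ is an $E$-multiple of $\delta^+(M(\chi))$ for $p<0$, and of $\delta^-(M(\chi))$ for $p\ge0$.

\subsection{Ball quotients}
Let $V$ have signature $(n-1,1)$, and let $Sh(V)$ be the Shimura variety of $U(V)$ over $\K$. Its product with the Shimura variety of $R_{\K/\Q}\mathbb G_m$ is a moduli space of pairs $(A_0,A)$ \cite{RSZ}. Here $A_0$ is an elliptic curve and $A$ is a polarized abelian variety, both with an action of $\K$, and $V={\rm Hom}_\K(H_1(A_0),H_1(A))$.

Let $\pi$ be an automorphic representation of $U(V)$ with cohomological cuspidal base change $\Pi$, and suppose that $\pi_f$ has a model over $E$. Let $\mathcal V$ be the corresponding coefficient system. The motive of the introduction is
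$$M={\rm Hom}_{U(V)(\A_f)}\big(\pi_f,H_!^{n-1}(Sh(V),\mathcal V)\big);$$
see \cite[\S2]{H97} and \cite{GHL2}. Any choice of $V$ and $\pi_f$ is allowed. Of the two conjugate Shimura data, we take the one that gives $M=M(\Pi)$, the CM motive, when $n=1$.

By \S\ref{descent}, $M$ has rank $n$. Its line of type $(p_r,q_r)$ comes from $\pi_r\otimes\pi_f$, where $\pi_r^\vee$ is the discrete series whose Harish-Chandra parameter has $a_r$ as its non-compact entry. As in \cite{GH,GHL2}, $L(s,R(M\otimes M'))$ is the family of the conjugates of $L(s,\Pi^\mot_f\times\Pi_f'^\mot)$.

\begin{lem}\label{pol}
We have $\delta^+(M)\delta^-(M)\in(2\pi i)^{-n(n-1)}E^\times$.
\end{lem}
\begin{proof}
Let $\theta$ be the conjugation of coordinates in an orthogonal basis of $V$. Conjugate the actions of $\K$ on $A_0$ and $A$, and compose level structures with $\theta$. This identifies the moduli space, together with its universal abelian schemes, with its complex conjugate. The identification twists the action of $U(V)(\A_f)$ and the coefficient system by $\theta$. Twisting by $\theta$ carries $\mathcal V$ to $\mathcal V^\vee$, and it carries $\pi_f$ to $\pi_f^\vee$ by \cite[Ch.~4, II.1]{MVW}. Poincar\'e duality now gives $M^c\cong M^\vee(1-n)$.
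\end{proof}

\subsection{Coherent cohomology}\label{coh}
Choose an orthogonal basis of $V$ whose last vector is negative. It gives a maximal compact subgroup $K_\infty=U(n-1)\times U(1)$, whose representations are defined over $\K$. On adelic unitary groups we use measures that are rational at the finite places and give the compact dual volume $1$ at infinity. By the Gauss--Bonnet theorem they are rational multiples of the Tamagawa measures.

Let $\pi_\infty=\pi_r$, with lowest $K_\infty$-type $W_\pi$, and identify $\pi_f$ with ${\rm Hom}_{K_\infty}(W_\pi,\pi)$. Then $W_\pi^\vee$ is the Cartan component of $\wedge^{r-1}\C^{n-1}\otimes F_\pi$. Here $U(1)$ has weight $-1$ on $\C^{n-1}$, and $F_\pi$ has $U(1)$-weight $p_r$ and $U(n-1)$-infinitesimal character $(a_i-\frac12)_{i\neq r}$. We use the following results of Harris and Faltings; see \cite{H90}, \cite[\S2]{H97}, \cite{H14} and \cite{GHL2}.
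\begin{itemize}
\item Let $\mathcal F_\pi$ be the automorphic vector bundle attached to $F_\pi$. Harmonic forms identify $\pi_f$ with its isotypic part in the interior coherent cohomology $H_!^{r-1}(Sh(V),\mathcal F_\pi)$. This cohomology is defined over $\K$, compatibly with the graded pieces of de Rham cohomology.
\item Pull-back to a sub-ball quotient is defined over $\K$, and is given by restriction of forms.
\item Serre duality is $(2\pi i)^{1-n}$ times integration. For our measures it is thus, up to $\K^\times$, the pairing $(f,f^\vee)$ on $\pi_f\times\pi_f^\vee$ obtained by contracting $W_\pi$ and integrating over $[U(V)]$.
\end{itemize}

So $\sigma$ induces a $\sigma$-linear isomorphism $\sigma^+:\pi_f\to\s\pi_f$, where $\s\pi$ has archimedean component $\pi_r$ and base change $\s\Pi$. A second one is
$$\sigma^-(f)=\overline{(c\sigma c)^+\bar f},$$
where $\overline W_\pi$ is identified with $W_\pi^\vee$ by a $\K$-rational Hermitian form. These two maps describe the rational structures of ${\rm gr}\,M^+$ and ${\rm gr}\,M^-$. By the definition of $Q_r$,
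\begin{equation}\label{qpi}
\sigma^-=q(\pi)\,\sigma^+,\qquad\text{where } q(\pi)=[Q_r(M)].
\end{equation}
Both maps respect the pairing $(\ ,\ )$, so $q(\pi^\vee)=q(\pi)^{-1}$.

If $V$ is definite, we take $W_\pi=\pi_\infty$ and let $\sigma^+=\sigma^-$ be the action of $\sigma$ on the values of algebraic modular forms. Then $q(\pi)=1$.

\section{Factorization of critical values}

\subsection{A non-vanishing result}
Non-vanishing of central twists by characters is a hard problem. Twists by representations of large rank are enough for us, and they can be produced by Poincar\'e series.

\begin{prop}\label{nv}
Let $\Xi_1,\dots,\Xi_t$ be motivic of weight $w$. There are integers $m$ and $D$ with the following property. For all integers $p'_1>\dots>p'_m$ with consecutive differences at least $D$, there is a sum $B$ of weight $-1-w$ with these Hodge numbers, such that $\Lambda(\Xi_i,B)\neq0$ for all $i$.
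\end{prop}
\begin{proof}
We may assume that $t\geq1$ and that the $\Xi_i$ are distinct. Take a split prime at which they are unramified. Choose an algebraic Hecke character $\nu$ of weight $-1-w$ that is ramified at exactly one of the two places above it. The unitary representations $\Xi_i^u=\Xi_i\nu\nrm^{-1/2}$ and their conjugate duals are then pairwise distinct.

Let $d$ be the sum of their ranks, and put $m=2d+1$. Consider the quasi-split groups $H=U(d,d)\subset G=U(d+1,d)$. Let $\tau$ be the representation of $H(\A_\Q)$ unitarily induced from $\bigotimes\Xi_i^u$. The Eisenstein series ${\rm Eis}(\phi)$, $\phi\in\tau$, are integrable on $[H]$, because their exponents are unitary. The map ${\rm Eis}$ is injective, because the summands of the constant term belong to distinct cuspidal representations.

Only the quasi-split form has the relevant parabolic subgroup, so the Vogan packet of $\tau_\infty$ consists of its own summands. In a tempered Vogan packet of a Gan--Gross--Prasad pair, some member has a non-zero integral of matrix coefficients \cite[Thms.~7.2.1, 12.4.1]{BP}. Hence every discrete series packet of $G(\R)$ contains a $\pi_\infty$ with a $K$-finite matrix coefficient $f$ such that $\tau_\infty(f|_H)\neq0$.

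We take the packet whose base change, twisted by $\nu_\infty$, has Hodge numbers $p'_k$. For $D$ large, $\pi_\infty$ is integrable and $f$ decays faster than a prescribed power of the norm \cite{TV}. Then
$$\int_{H(\R)}f(h)\,{\rm Eis}(\phi)(xh)\,dh={\rm Eis}(\tau(f|_H)\phi)(x),$$
and this is non-zero for some $\phi$ and $x$. As $H(\Q)$ is dense in $H(\R)$, we can take $x$ in $H(\A_f)$. After translating $\phi$, we can take $x=1$.

Let $U_H\subset H(\A_f)$ be an open compact subgroup fixing $\phi$. Let $U_k$ be open compact subgroups of $G(\A_f)$, normalized by $U_H$, that decrease to $\{1\}$. Put $f_k=f\otimes1_{U_HU_k}$ and $\Phi_k(g)=\sum_{\gamma\in G(\Q)}f_k(\gamma g)$. This is a cusp form of type $\pi_\infty$, and the series of absolute values is bounded \cite[Thm.~9.1]{Bo}. For $h\in H(\A_\Q)$ and $\gamma\notin H(\Q)$, we have $f_k(\gamma h)=0$ when $k$ is large. By dominated convergence,
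$$\lim_k\int_{[H]}\Phi_k\,{\rm Eis}(\phi)={\rm vol}(U_H)\int_{H(\R)}f(h)\,{\rm Eis}(\phi)(h)\,dh\neq0.$$

So some cuspidal $\pi$ with component $\pi_\infty$ has a non-zero period against ${\rm Eis}(\phi)$. Since $D\geq2$, its base change $B_0$ is an isobaric sum of conjugate self-dual cuspidal representations. None of the $\Xi_i^u$ is conjugate self-dual, so the parameter is $H$-regular in the sense of \cite{BPC}. For such parameters a non-zero period implies a non-zero central value \cite[Thm.~1.2.3.1]{BPC}. Thus $L(\frac12,\Xi_i^u\times B_0)\neq0$ for all $i$. Take $B=B_0\nu$.
\end{proof}

\subsection{Cross ratios}
We call a quadruple of sums $(\Sigma_1,\Sigma_2;\Sigma'_1,\Sigma'_2)$ \emph{matched} if the following holds. The points of $\Sigma_1$ can be coupled bijectively with those of $\Sigma_2$, and the points of $\Sigma'_1$ with those of $\Sigma'_2$, so that the couples are totally ordered. This means that for any two couples, both points of one lie above both points of the other. Put $\Lambda_{ij}=\Lambda(\Sigma_i,\Sigma'_j)$.

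\begin{lem}\label{cross}
Suppose that the quadruple is matched and that $\Lambda_{12}\Lambda_{21}\Lambda_{22}\neq0$. Then the three conjugate values are non-zero, and
$$\sigma\Lambda_{11}=[\Lambda_{12}]\,[\Lambda_{21}]\,[\Lambda_{22}]^{-1}\,\Lambda_{11}^\sigma .$$
\end{lem}
\begin{proof}
Between two consecutive couples on the same side there is room for a point of the other side: subtract $(\frac12,\frac12)$ from the coordinatewise minimum of the upper couple. Insert such points, and left points at the two ends if necessary. All four configurations then interlace.

We treat the inserted points one after another. For each, Proposition \ref{nv} gives a sum on its level that has this point, and whose other points are widely spaced and far above everything chosen before. We require a non-zero value against every representation of that level already present on the other side.

Next we restore the alternation among the far points by inserting Hecke characters. We put them on two new levels, one for each side. This is possible if the spacing was chosen large compared with all the levels.

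We obtain sums $T$, $T'$ such that all four pairs $(\Sigma_i\boxplus T,\Sigma'_j\boxplus T')$ interlace. By construction and by Lemma \ref{noncentral}, the values $\Lambda(\Sigma_i,T')$, $\Lambda(T,\Sigma'_j)$ and $\Lambda(T,T')$ are non-zero. Apply Theorem \ref{whit} to the four pairs. It shows that the conjugates of these values, and of $\Lambda_{12},\Lambda_{21},\Lambda_{22}$, are non-zero. In the cross ratio of the four identities, the auxiliary values and the factors $a$ and $b$ cancel.
\end{proof}

Taking $\Sigma_1=\Sigma_2$ and $\Sigma'_1=\Sigma'_2$, we see that the non-vanishing of a critical value $\Lambda(\Xi,\Xi')$ is preserved by $\sigma$.

\subsection{Proof of Theorem \ref{thmA}}
Call a critical pair of sums \emph{good} if it satisfies the product of the formulas \eqref{fact} over all pairs of summands. This notion is symmetric in the two sides.

We first define the $\rho_j$. For a character put $\rho_0(\chi)=[\delta^+(M(\chi))]$ and $\rho_1(\chi)=[\delta^-(M(\chi))]$. Then all critical pairs of characters are good.

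Let $\Xi$ have weight $w$. Call $j$ \emph{wide} if $j\in\{0,n\}$ or $p_j-p_{j+1}\geq2$. In that case there is a character $\chi$ whose right point has level $w+1$, lies below $j$ points of $\Xi$, and lies above the others. Define $\rho_j(\Xi)$ by requiring one such pair $(\Xi,\chi)$ to be good.

Call a sum of a single weight \emph{sparse} if its Hodge numbers differ by at least $10$. A \emph{probe} for $\Xi$ is a sparse sum $B$ of weight $-1-w$ with $\Lambda(\Xi,B)\neq0$ and $p_1+p'_k\le-10$ for $k\geq2$. Its \emph{index} is $j(1)$, and its points with $k\geq2$ are its \emph{far points}. Probes exist by Proposition \ref{nv}. If $j$ is not wide, define $\rho_j(\Xi)$ by requiring $(\Xi,B)$ to be good for one probe of index $j$. All other $\rho$'s in this condition have wide indices.

For a matched quadruple, the cross ratio of the products of $\rho$'s is $1$. So Lemma \ref{cross} gives the following rule: \emph{if three of the four pairs are good and have non-zero values, then the fourth is good}. We may also cancel from a good pair any good factor with non-zero value.

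\medskip\noindent\emph{Step 1: Different levels.}
Let $\Xi^0$ be a sum of characters with the types of $\Xi$. Let $(\Xi,\chi)$ be critical, with different levels. The index $j$ of $\chi$ is then wide. Let $\chi_j$ be the character that defines $\rho_j(\Xi)$. The rule for $(\Xi,\Xi^0;\chi,\chi_j)$ shows that $(\Xi,\chi)$ is good. The rule for $(\Xi,\Xi^0;\Xi',\Xi'^0)$ then shows that every critical pair with different levels is good.

\medskip\noindent\emph{Step 2: Sparse pairs on the same level $w$.}
Each point has at most one point of the other side at distance less than $5$. Move each point away from this neighbour, if there is one. Left points are moved by $(1,2)$ or $-(2,1)$, and right points by $(2,1)$ or $-(1,2)$. Let $C$ and $C'$ be sums of characters with the new points; their levels are $w-1$ and $w+1$. Then $(\Xi,C;\Xi',C')$ is matched, and Step 1 shows that $(\Xi,\Xi')$ is good.

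\medskip\noindent\emph{Step 3: A replacement principle.}
Let $X_1,X_2$ be sums with right points on the levels $w$ and $w+1$, and suppose that $(\Xi,\Xi;X_1,X_2)$ is matched. For each point of $\Xi$, choose a sparse sum on the left which has this point and whose other points are far below all earlier ones. By Proposition \ref{nv} we can make its values against $X_1$ and $X_2$ non-zero. Let $A$ be the sum of these pieces. Let $C$ be a sum of characters whose points are the far points of $A$ minus $(1,0)$.

Then $(\Xi\boxplus C,A;X_1,X_2)$ is matched. Using Step 1 to cancel $C$, we obtain: if $(A,X_1)$, $(A,X_2)$ and $(\Xi,X_2)$ are good and $\Lambda(\Xi,X_2)\neq0$, then $(\Xi,X_1)$ is good.

\medskip\noindent\emph{Step 4: Probes.}
Let $B_1$ and $B_2$ be probes of the same index, with the far points of $B_2$ well above all points of $B_1$. We also allow $B_1$ to be a character of that index on level $w+1$. Let $C_i$ be a sum of characters whose points are the far points of $B_i$ plus $(1,0)$. Apply Step 3 to $B_1\boxplus C_2$ and $B_2\boxplus C_1$. The pairs involving $A$ are good by Steps 1 and 2. Hence $(\Xi,B_1)$ is good if and only if $(\Xi,B_2)$ is.

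A given probe, and the probe or character that defines $\rho_j(\Xi)$, can both be compared with one $B_2$. So $(\Xi,B)$ is good for every probe $B$.

\medskip\noindent\emph{Step 5: The general case.}
Let $\Xi$ and $\Xi'$ be on the same level. For each point of $\Xi'$, choose a probe for $\Xi$ with this lowest point, keeping all far points widely separated. Let $X_2$ be the sum of these probes. Let $X_1=\Xi'\boxplus C'$, where the characters in $C'$ have the far points of $X_2$ plus $(1,0)$.

In Step 3, the pieces of $A$ are then probes for $\Xi'$. So $(A,X_1)$ and $(\Xi,X_2)$ are good by Steps 4 and 1, and $(A,X_2)$ is good by Step 2. Hence $(\Xi,X_1)$ is good, and so is $(\Xi,\Xi')$. \qed

\subsection{Complements}
\begin{lem}\label{props}
We have $\rho_j(\Xi^c)=\rho_{n-j}(\Xi)$ and $\rho_j(\Xi\nrm)=\kappa^n\rho_j(\Xi)$. If $\Pi$ is a base change from a definite unitary group and $\omega$ is the central character of $\Pi^\mot$, then $\rho_0(\Pi^\mot)=\rho_0(\omega)$ and $\rho_n(\Pi^\mot)=\rho_1(\omega)$.
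\end{lem}
\begin{proof}
The first two relations hold for characters. Apply \eqref{fact} to both sides of $\Lambda(\Xi^c,\Xi'^c)=\Lambda(\Xi,\Xi')$ and of $\Lambda(\Xi\nrm,\Xi')=\Lambda(\Xi,\Xi'\nrm)$. Characters $\Xi'$ give the relations for wide $j$, and then probes give them for all $j$.

The last assertion is the definite case of Harris's theorem on $GL_n\times GL_1$ (\cite[Thm.~3.5.13]{H97}; \cite[Thm.~2]{GuL} in Galois equivariant form). In that case the Petersson norm is the CM period of the central character; see \cite{Lin2} and \cite[\S2]{GHL1}. In our notation, the theorem says that $L(0,\Pi^\mot_f\otimes\chi_f)$ is equivariantly a multiple of $\delta^+(M(\omega\chi^n))$, if $0$ is critical, all $p_i+p(\chi)$ are negative, and the weight of $\chi$ is sufficiently negative. This gives $\rho_0$, and conjugation gives $\rho_n$.
\end{proof}

Put $R_j(\Pi)=\kappa^{n(n-1)/2}\rho_j(\Pi^\mot)$. Since $\omega\omega^c=\nrm^{-n(n-1)}$, we have
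\begin{equation}\label{R0Rn}
R_0(\Pi)R_n(\Pi)=1
\end{equation}
for every base change from a definite group.

Let $\Pi'$ have rank $n-1$ and parameters $b_1>\dots>b_{n-1}$. Then $L(\frac12,\Pi_f\times\Pi_f'^\vee)=\Lambda(\Pi^\mot,(\Pi'^\mot)^c\nrm^{n-1})$. If this value is not zero, Theorem \ref{thmA} and Lemma \ref{props} give
\begin{equation}\label{central}
[L(\tfrac12,\Pi_f\times\Pi_f'^\vee)]=\kappa^{n(n-1)/2}\prod_{k=1}^{n-1}R_{\#\{i:a_i>b_k\}}(\Pi)\prod_{i=1}^nR_{\#\{k:b_k>a_i\}}(\Pi').
\end{equation}

\section{Period relations and the main results}

From now on $G=U(V)\supset H=U(V')$, where $n=\dim V\geq2$. Either $V$ is definite and $V'$ is any hyperplane, or $V$ has signature $(n-1,1)$ and $V'$ is as in Lemma \ref{hyperplane}. We choose the orthogonal basis so that $V'=e_{n-1}^\perp$. Let $\pi$ be an automorphic representation of $G$ with cohomological cuspidal base change $\Pi$.

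\subsection{The archimedean constant}\label{arch}
We choose a discrete series $\tau_\infty$ of $H(\R)$, with parameters $(b_i)$. In the definite case we take $b_i=a_i-\frac12$. In the indefinite case let $\pi_\infty=\pi_r$, and assume that
\begin{equation}\label{room}
r=1,\qquad\text{or}\qquad 1<r<n\ \text{ and }\ a_{r-1}-a_r\geq2.
\end{equation}
We take
$$b_i=a_{i+1}+\tfrac12\ \ (i\le r-2),\quad b_{r-1}=a_{r-1}-\tfrac12,\quad b_r=a_r+\tfrac12,\quad b_i=a_i-\tfrac12\ \ (i>r),$$
with non-compact entry $b_r$. The resulting order is $a_1>b_1>a_2>\dots>b_{n-1}>a_n$, except that $a_r$ and $b_r$ are interchanged. This is a Gan--Gross--Prasad interlacing pattern. By He's theorem \cite{He}, $\tau_\infty$ is therefore a subrepresentation of $\pi_\infty|_{H(\R)}$. Its lowest $K$-type $W_\tau$ occurs once in $W_\pi$.

\begin{prop}\label{archprop}
Let $v$ be a unit vector in $W_\tau\subset W_\pi$. The projection of $v$ to the $\tau_\infty$-isotypic subspace of $\pi_\infty$ has squared norm in $\Q^\times$.
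\end{prop}
\begin{proof}
The definite case is trivial. Otherwise, pass to contragredients and label representations of $U(n-1)$ and $U(n-2)$ by their infinitesimal characters. We use the Gelfand--Tsetlin basis \cite{GG,Ot}. The $U(n-1)$-types $\ell$ of $\pi_r^\vee$ have multiplicity one and are given by
$$\ell_1>a_1>\dots>\ell_{r-1}>a_{r-1},\qquad a_{r+1}>\ell_r>\dots>a_n>\ell_{n-1}.$$
In the lowest one, $\ell^0$, we have $\ell_i^0=a_i+\frac12$ for $i<r$ and $\ell^0_i=a_{i+1}-\frac12$ for $i\geq r$. The lowest type $\nu$ of $\tau_\infty^\vee$ is
$$\nu_i=a_{i+1}+1\ \ (i\le r-2),\qquad\nu_{r-1}=a_{r-1},\qquad\nu_i=a_{i+1}-1\ \ (i\geq r).$$

Suppose that $\ell$ contains $\nu$, with the correct weight of $U(1)$. That weight fixes $\sum\ell_i$. If $r=1$, interlacing forces $\ell=\ell^0$, and the squared norm is $1$. If $r>1$, it forces
$$\ell=\ell^0+k(1,0,\dots,0,-1),\qquad k\geq0.$$
Fix the rows of the pattern below $\nu$, in such a way that $\nu_{r-1}$ can be lowered by $1$. This gives orthonormal vectors $v_k$. By Schur's lemma we may assume $v=v_0$.

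Let $w=\sum w_kv_k$ be the corresponding vector in a copy of $\tau_\infty^\vee$. The type obtained from $\nu$ by lowering $\nu_{r-1}$ does not occur in $\tau_\infty^\vee$. So $E_{n,n-2}w$ has no component of that type.

Consider the coefficient of $E_{n,n-2}=[E_{n,n-1},E_{n-1,n-2}]$ that lowers $\ell_j$ and $\nu_{r-1}$. By the Gelfand--Tsetlin formulas, its squared modulus is
$$\left|\frac{\prod_{i}(a_i-\ell_j+\frac12)\prod_{i\neq r-1}(\nu_i-\ell_j+\frac12)\prod_{i\neq j}(\ell_i-\nu_{r-1}+\frac12)}{\prod_{i\neq j}(\ell_i-\ell_j)(\ell_i-\ell_j+1)}\right|,$$
up to a positive factor independent of $\ell$ and $j$. The contribution of $v_{k+1}$ with $j=1$ must cancel that of $v_k$ with $j=n-1$. In both, the denominators with $1<i<n-1$ cancel the second product and all of the first, except its factors for $a_1$, $a_r$ and $a_n$. Put
$$A=a_1-a_n+1,\qquad B=a_r-a_n+1,\qquad C=a_1-a_{r-1}+1.$$
What remains is
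$$\frac{|w_{k+1}|^2}{|w_k|^2}=\frac{A+2k+2}{A+2k}\cdot\frac{(B+k)(C+k)}{(A-B+1+k)(A-C+1+k)}.$$
In particular $w$ is determined by $w_0$. So $\tau_\infty$ occurs once, and we may take $w_0=1$.

Put $t_k=|w_k|^2(A-B+k)(A-C+k)/(A+2k)$. Then
$$t_k-t_{k+1}=(A-B-C)|w_k|^2 .$$
Here $A-B-C=a_{r-1}-a_r-1>0$, and $t_k=O(k^{-2(A-B-C)})$. Summing over $k$, we find that the squared norm of the projection is
$$\|w\|^{-2}=\frac{(a_1-a_n+1)(a_{r-1}-a_r-1)}{(a_1-a_r)(a_{r-1}-a_n)}.\qedhere$$
\end{proof}

\subsection{Non-vanishing of a period}
The next lemma is the Burger--Sarnak argument \cite{BS}, in the form used by Harris and Li \cite{HL}.

\begin{lem}\label{bs}
There is a cuspidal representation $\tau$ of $H$, with component $\tau_\infty$ and with cuspidal base change $\Pi'$, such that integration over $[H]$ does not vanish on $\pi\otimes\tau^\vee$.
\end{lem}
\begin{proof}
Fix a split prime $p$ and a unitary supercuspidal representation $\tau_p$ of $H(\Q_p)$. The restriction of the tempered representation $\pi_p$ to $H(\Q_p)$ is the Gelfand--Graev representation, which weakly contains $\tau_p$.

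Let $\mathcal H\subset L^2([H])$ be the closed span of the restrictions of the forms in $\pi$. Hecke translates of $[H]$ at another split prime equidistribute in $[G]$, by \cite{COU} and because $\det:H\to U(1)$ is surjective. So on $H(\R)\times H(\Q_p)$, the diagonal matrix coefficients of $\pi$ are limits of averages of those of $\mathcal H$. Hence $\tau_\infty\otimes\tau_p$ is weakly contained in $\mathcal H$.

The unramified twists of $\tau_p$ form an open subset of the unitary dual, and the corresponding part of $L^2([H])$ is cuspidal. We obtain cuspidal representations $\tau^{(k)}\subset\mathcal H$, supercuspidal at $p$, with $\tau^{(k)}_\infty\to\tau_\infty$. Their base changes are cuspidal.

Write the archimedean parameter of such a base change as a sum of characters $z^{-x}\bar z^{y}$, with $x+y\in\Z$. By conjugate self-duality, the $x$ and the $y$ form the same multiset. This multiset tends to $\{b_i\}$. By the bound towards the Ramanujan conjecture in \cite{MS}, $|{\rm Re}(x-y)|\le1-\delta$ with $\delta>0$ depending only on $n$. For $k$ large this forces $x=y\in\frac12\Z$. So $\tau_\infty^{(k)}$ has the infinitesimal character of $\tau_\infty$. Such representations form a finite, hence closed, subset of the unitary dual. Thus $\tau^{(k)}_\infty=\tau_\infty$ for some $k$.
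\end{proof}

\subsection{The Ichino--Ikeda formula}
Put $\alpha(\Pi)=[L^S(1,\Pi,{\rm As}^{(-1)^n})]$. This does not depend on the large finite set $S$, because the unramified factors are equivariant.

\begin{prop}\label{II}
For $\tau$ as in Lemma \ref{bs}, the value $L(\frac12,\Pi_f\times\Pi_f'^\vee)$ is not zero, and
$$\frac{q(\tau)}{q(\pi)}=\kappa^{n(n+1)/2}\,\frac{[L(\frac12,\Pi_f\times\Pi_f'^\vee)]}{\alpha(\Pi)\,\alpha(\Pi')}.$$
\end{prop}
\begin{proof}
Fix $\K$-rational embeddings $W_\tau\subset W_\pi$ and $W_\tau^\vee\subset W_\pi^\vee$, compatible with the pairings. For $f\in\pi_f$ and $g\in\tau^\vee_f$, define $\mathcal P(f,g)$ by contracting $W_\tau$ and integrating over $[H]$. Define $\mathcal P^\vee$ on $\pi_f^\vee\times\tau_f$ in the same way. We claim that
\begin{equation}\label{Prat}
\sigma\mathcal P(f,g)=\mathcal P(\sigma^+f,\sigma^+g),\qquad\sigma\mathcal P^\vee(f^\vee,g^\vee)=\mathcal P^\vee(\sigma^-f^\vee,\sigma^-g^\vee).
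\end{equation}
The second identity is the complex conjugate of the first, applied to $c\sigma c$. In the definite case the first is clear, since $\mathcal P$ is a finite sum with rational weights.

In the indefinite case, $(b_i)_{i\neq r}$ interlaces $(a_i)_{i\neq r}$, and $b_r+\frac{n-2}2=a_r+\frac{n-1}2$. So $F_\tau$ is a summand of $F_\pi$. Consider the $\K$-rational restriction map
$$H_!^{r-1}(Sh(V),\mathcal F_\pi)\to H_!^{r-1}(Sh(V'),\mathcal F_\tau),$$
followed by Serre duality with $g$. The result is $\gamma\,\mathcal P(f,g)$. Up to $\K^\times$, the constant $\gamma\in\K$ is given by the composite
$$W_\pi^\vee\subset\wedge^{r-1}\C^{n-1}\otimes F_\pi\to\wedge^{r-1}\C^{n-2}\otimes F_\tau\to W_\tau^\vee.$$
The adjoint of this map sends a highest weight vector to the Cartan product of two non-zero vectors. By the Borel--Weil theorem such a product is non-zero. So $\gamma\neq0$, and \eqref{Prat} follows.

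The Ichino--Ikeda formula \cite[Thm.~1.10]{BPLZZ} says that, for decomposable vectors,
$$\frac{\mathcal P(f,g)\,\mathcal P^\vee(f^\vee,g^\vee)}{(f,f^\vee)(g,g^\vee)}=\lambda\,\frac{L^S(\frac12,\Pi\times\Pi'^\vee)\prod_{i=1}^nL^S(i,\varepsilon_\K^i)}{L^S(1,\Pi,{\rm As}^{(-1)^n})L^S(1,\Pi',{\rm As}^{(-1)^{n-1}})}\prod_{v\in S}I_v .$$
Here $\varepsilon_\K$ is the quadratic character of $\K$, and $I_v$ is the integral over $H(\Q_v)$ of the product of normalized matrix coefficients. For our measures, $\lambda$ is a non-zero rational number depending only on $V$.

By Schur orthogonality, $I_\infty$ is a non-zero rational multiple of the number in Proposition \ref{archprop}, divided by the formal degree of $\tau_\infty$. For our measure that degree is rational. So $I_\infty\in\Q^\times$. By Lemma \ref{bs} and the same formula for arbitrary vectors, the central value and all local forms are non-zero. We can therefore choose $f$, $g$, $f^\vee=\bar f$ and $g^\vee=\bar g$ so that both sides are non-zero.

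Now apply $\sigma$, and compare with the formula for the images of the four vectors under $\sigma^+$. By \eqref{Prat} and \eqref{qpi}, the left sides differ by $q(\pi^\vee)q(\tau)=q(\tau)/q(\pi)$. On the right, the finite $I_v$ are equivariant (\cite[\S4.1.5]{H13}, \cite{GL}), and so are the Euler factors of $L(\frac12,\Pi\times\Pi'^\vee)$ at $S$. Finally, $\prod_iL^S(i,\varepsilon_\K^i)\in\K^\times(2\pi i)^{n(n+1)/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
\emph{Step 1: Definite groups.} We show that every cohomological cuspidal base change $\Pi$ from a definite group satisfies
\begin{equation}\label{ad}
\alpha(\Pi)=\kappa^{n(n+1)/2}\prod_{j=1}^{n-1}R_j(\Pi).
\end{equation}
For $n=1$ this is the formula for $L(1,\varepsilon_\K)$. For $n\geq2$, Proposition \ref{II}, \eqref{central} and \eqref{R0Rn} give
$$\alpha(\Pi)\alpha(\Pi')=\kappa^{n^2}\prod_{j=1}^{n-1}R_j(\Pi)\prod_{k=1}^{n-2}R_k(\Pi'),$$
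and \eqref{ad} follows by induction.

\medskip\noindent\emph{Step 2: Ball quotients.} Let $\pi_\infty=\pi_r$, and let $\Pi$ also be a base change from a definite group. Suppose that $r\in\{1,n\}$, or that one of $a_{r-1}-a_r$ and $a_r-a_{r+1}$ is at least $2$. We show by induction on $n$ that
\begin{equation}\label{key}
q(\pi)=R_r(\Pi)/R_{r-1}(\Pi).
\end{equation}
For $n=1$ both sides equal $[\delta^-(M)/\delta^+(M)]$.

Let $n\geq2$. Replacing $\pi$ by $\pi^\vee$ replaces $r$ by $n+1-r$. It inverts both sides of \eqref{key}, by \S\ref{coh} and Lemma \ref{props}. So we may assume \eqref{room}.

Take $\tau$ as in Lemma \ref{bs}. By Lemma \ref{hyperplane}, $\Pi'$ is a base change from a definite group. Moreover, either $r=n-1$, or $b_r-b_{r+1}=a_r-a_{r+1}+1\geq2$. So the induction hypothesis applies to $\tau$.

Compared with the alternating order, only two counts in \eqref{central} change. There are $r-1$ of the $a_i$ above $b_r$, instead of $r$. There are $r$ of the $b_k$ above $a_r$, instead of $r-1$. Hence Proposition \ref{II}, \eqref{R0Rn} and \eqref{ad} give
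$$\frac{q(\tau)}{q(\pi)}=\frac{R_{r-1}(\Pi)}{R_r(\Pi)}\cdot\frac{R_r(\Pi')}{R_{r-1}(\Pi')}.$$
This proves \eqref{key}.

Under Hypotheses \ref{hyp}, \eqref{key} applies to every $r$. It says that $[Q_r(M)]=\rho_r(\Pi^\mot)/\rho_{r-1}(\Pi^\mot)$. The value of $\rho_0(\Pi^\mot)$ is given by Lemma \ref{props}. \qed

\subsection{Proof of Theorem \ref{main}}
Theorem \ref{thmB} for $j=n$, together with Lemma \ref{props}, shows that $\delta^-/\delta^+$ is the same for $M$ and for $M(\omega)$, up to $E^\times$. By Lemma \ref{pol}, so is $\delta^+\delta^-$. Dividing, we obtain $\epsilon(M)^2\in E^\times$. The same holds for $M'$.

Apply Theorem \ref{thmA} to $(\Pi^\mot,\Pi'^\mot\nrm^m)$, and insert Lemma \ref{props} and Theorem \ref{thmB}. As $\sigma$ is arbitrary, we find that $L(m,R(M\otimes M'))$ lies in
$$E\cdot(2\pi i)^{mnn'}\,\delta^+(M(\omega))^{n'}\,\delta^+(M(\omega'))^{n}\prod_{p_i+p'_k\geq m}Q_i(M)Q_k(M').$$
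By Lemma \ref{cplus}, this is $E\cdot\epsilon(M)^{-n'}\epsilon(M')^{-n}c^+(R(M\otimes M')(m))$. The main assertion follows, and with it (1) and (3).

For (2), note that $N(M)$ has Hodge type $(0,0)$, that $\delta^+(N(M))=\epsilon(M)$, and that $Q_1(N(M))\in E^\times$. By Lemma \ref{cplus}, twisting by $N(M)\otimes N(M')$ multiplies $c^+$ by $(\epsilon(M)\epsilon(M'))^{nn'}$. For odd $n$ and $n'$, this equals $\epsilon(M)^{n'}\epsilon(M')^n$ up to $E^\times$. \qed

\begin{rem}
Suppose that $\Pi$ descends to all signatures and that $\mu_i-\mu_{i+1}\geq2$, as in \cite{GH}. Harris's theorem on $GL_n\times GL_1$, in the normalization of \cite{Lin1}, then says that the $R_j(\Pi)$ are the $[P^{(j)}(\Pi)]$, with the signatures suitably labelled. So Theorem \ref{thmA} contains the main theorem of \cite{GH} in Lin's refined form. Theorem \ref{thmB} establishes the comparison of $P^{(j)}(\Pi)$ with motivic periods proposed there, up to the factor $\epsilon(M)$.
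\end{rem}

\subsection{What remains open}
Besides the descent hypothesis, two things separate Theorem \ref{main} from Deligne's conjecture for all of these tensor products.

The first is the factor $\epsilon(M)$. Apart from Lemma \ref{pol}, our relations compare the two de Rham structures on $M_\C$ with each other, and never with $M_B$. They therefore determine only the square of $\delta^+(M)$. Part (3) of the theorem shows that the question cannot be avoided: for even $n$, Deligne's conjecture for one non-zero critical value of one character twist of $M$ already implies $\epsilon(M)\in E$. Conversely, that single case would imply the conjecture for all $M'$ and all $m$ in the theorem.

The second is Hypothesis \ref{hyp}(2). If $a_{r-1}-a_r=a_r-a_{r+1}=1$, the series in Proposition \ref{archprop} diverges and $\tau_\infty$ becomes a limit of discrete series. Lemma \ref{bs} then no longer produces $\tau$. Theorem \ref{thmA} still holds in this case, but we have not identified $\rho_r/\rho_{r-1}$ with a period of $M$.

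\begin{thebibliography}{BPLZZ}
\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the Archimedean case}, Ast\'erisque 418 (2020).
\bibitem[BPC]{BPC} R. Beuzart-Plessis, P.-H. Chaudouard, \emph{The global Gan--Gross--Prasad conjecture for unitary groups. II. From Eisenstein series to Bessel periods}, arXiv:2302.12331.
\bibitem[BPLZZ]{BPLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, \emph{Isolation of cuspidal spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021).
\bibitem[Bl]{Bl} D. Blasius, \emph{On the critical values of Hecke $L$-series}, Ann. of Math. 124 (1986).
\bibitem[Bo]{Bo} A. Borel, \emph{Introduction to automorphic forms}, Proc. Sympos. Pure Math. 9 (1966).
\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
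\bibitem[BS]{BS} M. Burger, P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).
\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[Ch]{Ch} S.-Y. Chen, \emph{Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture}, arXiv:2205.15382.
\bibitem[Cl]{Cl} L. Clozel, \emph{Motifs et formes automorphes}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem[COU]{COU} L. Clozel, H. Oh, E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).
\bibitem[De]{De} P. Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33.2 (1979).
\bibitem[Fr]{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'ENS 31 (1998).
\bibitem[FS]{FS} J. Franke, J. Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).
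\bibitem[GG]{GG} I. M. Gelfand, M. I. Graev, \emph{Finite-dimensional irreducible representations of the unitary and the full linear groups, and related special functions}, Izv. Akad. Nauk SSSR Ser. Mat. 29 (1965).
\bibitem[GH]{GH} H. Grobner, M. Harris, \emph{Whittaker periods, motivic periods, and special values of tensor product $L$-functions}, J. Inst. Math. Jussieu 15 (2016); ar\-Xiv:1308.5090.
\bibitem[GHL1]{GHL1} H. Grobner, M. Harris, J. Lin, \emph{Deligne's conjecture for automorphic motives over CM-fields}, arXiv:1802.02958.
\bibitem[GHL2]{GHL2} H. Grobner, M. Harris, J. Lin, \emph{Factorization of periods, construction of automorphic motives and Deligne's conjecture over CM-fields}, arXiv:2509.02303.
\bibitem[GL]{GL} H. Grobner, J. Lin, \emph{Special values of $L$-functions and the refined Gan--Gross--Prasad conjecture}, Amer. J. Math. 143 (2021).
\bibitem[GuL]{GuL} L. Guerberoff, J. Lin, \emph{Galois equivariance of critical values of $L$-functions for unitary groups}, arXiv:1612.09590.
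\bibitem[H90]{H90} M. Harris, \emph{Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes}, J. Differential Geom. 32 (1990).
\bibitem[H97]{H97} M. Harris, \emph{$L$-functions and periods of polarized regular motives}, J. Reine Angew. Math. 483 (1997).
\bibitem[H13]{H13} M. Harris, \emph{$L$-functions and periods of adjoint motives}, Algebra Number Theory 7 (2013).
\bibitem[H14]{H14} M. Harris, \emph{Testing rationality of coherent cohomology of Shimura varieties}, Contemp. Math. 614 (2014).
\bibitem[HL]{HL} M. Harris, J.-S. Li, \emph{A Lefschetz property for subvarieties of Shimura varieties}, J. Algebraic Geom. 7 (1998).
\bibitem[He]{He} H. He, \emph{On the Gan--Gross--Prasad conjecture for $U(p,q)$}, Invent. Math. 209 (2017).
\bibitem[IY]{IY} A. Ichino, S. Yamana, \emph{Periods of automorphic forms: the case of $GL_{n+1}\times GL_n$}, Compos. Math. 151 (2015).
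\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem[JS81]{JS81} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).
\bibitem[JS83]{JS83} H. Jacquet, J. Shalika, \emph{The Whittaker models of induced representations}, Pacific J. Math. 109 (1983).
\bibitem[Ja]{Ja} F. Januszewski, \emph{The archimedean Ichino--Ikeda constant for $U(n-1,1)\supset U(n-2,1)$ and period relations of Grobner, Harris and Lin}, arXiv:2611.39944.
\bibitem[JLS]{JLS} Y. Jin, D. Liu, B. Sun, \emph{Archimedean period relations for Rankin--Selberg convolutions}, arXiv:2412.18805.
\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem[Lin1]{Lin1} J. Lin, \emph{Period relations for automorphic induction and applications, I}, arXiv:1511.03517.
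\bibitem[Lin2]{Lin2} J. Lin, \emph{Special values of automorphic $L$-functions for $GL_n\times GL_{n'}$ over CM fields, factorization and functoriality of arithmetic automorphic periods}, thesis, arXiv:1511.03519.
\bibitem[MVW]{MVW} C. M{\oe}glin, M.-F. Vign\'eras, J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.
\bibitem[MW89]{MW89} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'ENS 22 (1989).
\bibitem[MW95]{MW95} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[MS]{MS} W. M\"uller, B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$}, Geom. Funct. Anal. 14 (2004).
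\bibitem[Ot]{Ot} U. Ottoson, \emph{A classification of the unitary irreducible representations of $SU(N,1)$}, Comm. Math. Phys. 10 (1968).
\bibitem[RSZ]{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{On Shimura varieties for unitary groups}, Pure Appl. Math. Q. 17 (2021).
\bibitem[Sch]{Sch} N. Schappacher, \emph{Periods of Hecke characters}, Lecture Notes in Math. 1301, 1988.
\bibitem[Sen]{Sen} S. Sen, \emph{Lie algebras of Galois groups arising from Hodge--Tate modules}, Ann. of Math. 97 (1973).
\bibitem[TV]{TV} P. Trombi, V. S. Varadarajan, \emph{Asymptotic behaviour of eigenfunctions on a semisimple Lie group: the discrete spectrum}, Acta Math. 129 (1972).
\end{thebibliography}

\end{document}
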